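\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{claim}[thm]{Claim}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{theorem}[thm]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{remark}
\newtheorem{setup}[thm]{}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\hT}{\widehat{\mathbb{T}}}
\newcommand{\hf}{\hat{f}}
\newcommand{\hx}{\hat{x}}
\newcommand{\hy}{\hat{y}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[Topological Anosov maps]{Four-manifolds with topological Anosov maps}
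\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed topological four-manifold is homeomorphic to a flat
manifold if it has a transitive topological Anosov covering map with
two-dimensional stable sets. If the map is special, it is conjugate to an
affine map, as asked by Aoki and Hiraide. The map need not be invertible, and
no smooth structure is assumed. It follows that every transitive expansive
homeomorphism with shadowing on a closed four-manifold is algebraic.
\end{abstract}

\maketitle

\section{Introduction}

Manifolds are topological and connected unless stated otherwise. Let
$f : M \to M$ be a covering map of a closed manifold; homeomorphisms are allowed.
Its {\it natural extension} is the shift $\hf$ on the space of full orbits
$$\hM := \{\hx = (x_i)_{i \in \Z} \, ; \, f(x_i) = x_{i+1}\}.$$
We call $f$ a {\it topological Anosov covering}, or {\it TA-covering}, if it
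has the following two properties.
\begin{itemize}
\item[(i)] ({\it Expansivity}) There is a $c > 0$ such that two full orbits
with $\dist(x_i, y_i) \le c$ for all $i$ are equal.
\item[(ii)] ({\it Shadowing}) For every $\varepsilon > 0$ there is a
$\delta > 0$ such that every $\delta$-pseudo-orbit stays $\varepsilon$-close to
an orbit.
\end{itemize}
An invertible TA-covering is an {\it Anosov homeomorphism}; equivalently,
$(M,f)$ is a Smale space. The local stable set of a point depends only on that
point, whereas its local unstable set may depend on the choice of a past
(see \ref{basic}). We call $f$ {\it special} if the germ of the local unstable
set is always independent of this choice. Homeomorphisms are special.

Aoki and Hiraide asked whether every special TA-covering of a closed
topological manifold is conjugate to a hyperbolic endomorphism of an
infra-nilmanifold (cf.~\cite{AH} and the introduction of \cite{MT}; one has to
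allow affine endomorphisms, by \cite{De}). This is the topological and
non-invertible form of the classification problem for Anosov diffeomorphisms.

Most known results assume that $M$ is already a torus or an
(infra-)nilmanifold; see \cite{Hi}, \cite{Sumi}, \cite{MT} and \cite{Do}, which
extend the theorems of Franks \cite{Fr} and Manning \cite{Ma}. Nekrashevych
\cite{Ne} treats locally connected Smale spaces with pinched spectrum, and those
whose product structure becomes global on a virtually nilpotent cover. He also
proves the following form of the Franks--Newhouse theorem.

\begin{theorem}\label{NeThm} {\rm (cf.~\cite{Ne})}
A connected and locally connected Smale space whose local stable sets, or whose
local unstable sets, are locally homeomorphic to $\R$ is conjugate to a hyperbolic
automorphism of a torus.
\end{theorem}

For homeomorphisms of manifolds, the first case left open by Theorem
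\ref{NeThm} is that of two-dimensional stable and unstable sets. There are
obstructions for smooth invertible maps of particular four-manifolds, such as
the geometric ones (cf.~\cite{Nf} and the references therein). Our main result
settles this case for all transitive TA-coverings.

\begin{theorem}\label{ThA}
Let $f$ be a transitive TA-covering of a closed topological four-manifold $M$,
with two-dimensional local stable sets. Then the following hold.
\begin{itemize}
\item[(1)] $M$ is homeomorphic to a flat manifold. Further, $f$ lifts to a finite
cover of $M$ homeomorphic to $\T^4$, and the natural extension of the lift is
conjugate to that of a hyperbolic linear endomorphism of $\T^4$.
\item[(2)] If $f$ is special, then $f$ is topologically conjugate to a
hyperbolic affine endomorphism of a flat manifold.
\end{itemize}
\end{theorem}

Theorems \ref{NeThm} and \ref{ThA} give the next two corollaries.

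\begin{corollary}\label{CorB}
Every transitive Anosov homeomorphism of a closed topological four-manifold is
topologically conjugate to a hyperbolic affine automorphism of a flat manifold.
In particular, there is none on a simply connected or on a non-smoothable closed
four-manifold.
\end{corollary}

\begin{corollary}\label{CorC}
{\rm (1)} A closed smooth four-manifold having a transitive $C^1$ Anosov
endomorphism with two-dimensional stable bundle is homeomorphic to a flat manifold.

{\rm (2)} Let $\Lambda$ be a transitive locally maximal hyperbolic set of a
diffeomorphism, in any ambient dimension. If $\Lambda$ is homeomorphic to a
closed four-manifold, then the dynamics on $\Lambda$ is conjugate to a hyperbolic
affine automorphism of a flat manifold.
\end{corollary}

\begin{remark}
(1) Shadowing is needed: a product of two pseudo-Anosov maps of surfaces of
genus two is expansive and transitive. Affine maps are special, so the
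hypothesis in Theorem \ref{ThA}(2) is also needed. A non-invertible example for
Theorem \ref{ThA} is $B \times B$ on $\T^2 \times \T^2$, where
$B = \left(\begin{smallmatrix} 3 & 1 \\ 1 & 1 \end{smallmatrix}\right)$.

(2) We do not solve the whole of the Aoki--Hiraide problem in dimension four.
Transitivity is assumed throughout, and non-invertible maps are treated only
when the stable sets have dimension two.
\end{remark}

The proof uses the two cohomology classes $u$, $s$ of Ruelle and Sullivan
\cite{RS}, which are eigenvectors of $f^*$. The main step is Theorem \ref{ThD}.
There we construct a smooth manifold $N$ with the cohomology of $M$ on which
$(f^n)^*u + s$ and $(f^n)^*u - s$ are symplectic classes, for some large $n$.
The difficulty is that $M$ has no smooth structure and, in general, no unstable
foliation. We smooth the stable and the unstable leaves separately, and use
Sullivan's duality \cite{Su} to find a closed form which is positive on each
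family. A high iterate of $f$ makes the two smooth structures almost compatible
at one fixed scale. One step of Reifenberg's smoothing \cite{Re} then produces
$N$. The forms on $N$ resemble those of Thurston on surface bundles \cite{Th}.

The first Chern classes of these forms are $f^*$-invariant, so they are
orthogonal to $u$ and $s$. This comparison of eigenvalues is the one used by
Zhang \cite[\S 2]{Zh} for the Chern classes of a projective variety and a sum of
nef eigenvectors. Theorems of Taubes, Bauer and Li now bound the Betti numbers of
all finite covers of $M$. We finish by counting periodic points in their Nielsen
classes, in the manner of \cite{Fr}, \cite{Hr} and \cite{Ma}.

\section{Proof of Theorem \ref{ThA}}

We first recall the facts on TA-coverings that we use. Cohomology is \v{C}ech
cohomology, with real coefficients unless others are shown.

\begin{setup}\label{basic}
Let $f$ be a transitive TA-covering of a closed manifold $M$, with $d \ge 1$
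sheets. Let $\pi : \hM \to M$ be the projection $\hx \mapsto x := x_0$. It is a
locally trivial bundle whose fibre is a point or a Cantor set. The images of its
fibres under $\hf^n$ shrink uniformly to points as $n \to \infty$. By transfer,
$f^*$ is bijective on $H^*(M)$. Hence so is $\pi^* : H^*(M) \to H^*(\hM)$.

Fix a small $\varepsilon > 0$, such that in particular $2\varepsilon$ is an
expansivity constant and $f$ is injective on closed $2\varepsilon$-balls. Set
$$\begin{aligned}
\rho_n(x,y) &:= \max_{0 \le i \le n} \dist(f^ix, f^iy), \\
W^s_\varepsilon(x) &:= \{y \in M \, ; \, \dist(f^ix, f^iy) \le \varepsilon
\ \text{for all} \ i \ge 0\}, \\
W^u_\varepsilon(\hx) &:= \{\hy \in \hM \, ; \, \dist(x_i,y_i) \le \varepsilon
\ \text{for all} \ i \le 0\}.
\end{aligned}$$
The map $\pi$ embeds $W^u_\varepsilon(\hx)$ in $M$, and its image is the local
unstable set of the Introduction. For (F1) and (F2) below see
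\cite[Chapters 2--5]{AH}; for (F3) see \cite{RS}, \cite{Pu} and \cite{Bo}.

\begin{itemize}
\item[(F1)] $(\hM,\hf)$ is a mixing Smale space. Its periodic points are dense,
and so is each unstable leaf. Conversely, a TA-covering of a connected manifold
with dense periodic points is transitive.

\item[(F2)] Let $\sigma$ be the local section of $\pi$ through $\hx$. The bracket
$$[\hy,z] := W^s_\varepsilon(y) \cap \pi W^u_\varepsilon(\sigma(z))$$
maps a neighbourhood of $(\hx,x)$ in
$W^u_\varepsilon(\hx) \times W^s_\varepsilon(x)$, of uniform size,
homeomorphically onto a neighbourhood of $x$. It is continuous in $(\hx,\hy,z)$,
and $f$ is a product map in these coordinates. The sets $W^s_\varepsilon$ are
uniformly contracted by $f^n$, and the sets $W^u_\varepsilon$ by $\hf^{-n}$.

\item[(F3)] Let $\log \lambda$ be the topological entropy. There are locally
finite measures $\mu^u$ and $\mu^s$ of full support on the unstable and the
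stable sets of $\hM$. They are invariant under stable and unstable holonomy
respectively, and
$$\mu^u(\hf E) = \lambda \, \mu^u(E), \qquad
\mu^s(\hf E) = \lambda^{-1} \mu^s(E).$$
There is a constant $C_0$ such that a subset of $M$ with all mutual
$\rho_n$-distances $> \varepsilon$ has at most $C_0\lambda^n$ points. In
particular, $\# \Fix(f^n) \le C_0 \lambda^n$.
\end{itemize}

Direct factors of a manifold are homology manifolds of complementary
dimensions, and those of dimension $\le 2$ are manifolds
(cf.~\cite[\S V.16]{Br}). So, under the assumption of Theorem \ref{ThA}, the
stable sets form a topological foliation $W^s$ of $M$ by surfaces. The unstable
sets form a lamination $W^u$ of $\hM$ by surfaces, with two-dimensional
transversals. We say that $f$ is {\it oriented} if $M$ and $W^s$ are oriented
and $f$ preserves both orientations. Then $W^u$ is oriented by (F2).
\end{setup}

\begin{theorem}\label{ThD}
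Under the assumption of Theorem $\ref{ThA}$, suppose that $f$ is oriented. Then
there are a closed smooth four-manifold $N$, a map $g : M \to N$ inducing an
isomorphism on integral cohomology, and symplectic forms $\omega_+$, $\omega_-$
on $N$ inducing opposite orientations, such that
$$c_1(N,\omega_\pm) \cdot [\omega_\pm] = 0 .$$
\end{theorem}

We need two lemmas on laminations. A {\it leafwise smooth structure} is an atlas
of flow boxes whose transition maps have continuous leafwise derivatives of all
orders. For laminations in three-manifolds, the first lemma is due to Calegari
\cite{Ca}.

\begin{lemma}\label{smooth}
Every compact metrizable lamination $Y$ by topological surfaces, with
finite-dimensional transversals, has a leafwise smooth structure.
\end{lemma}

\begin{proof}
Let $S$ be the standard smooth two-sphere. For a compact smooth subsurface
$V \subset S$, possibly empty, let $\mathcal{D}_V \subset \mathcal{H}_V$ be the
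groups of diffeomorphisms and of homeomorphisms which fix $V$ pointwise. They
carry the $C^\infty$ and the $C^0$ topology. We use the following classical facts.

\begin{itemize}
\item[(a)] Smooth structures on a surface exist and are unique up to
diffeomorphism, also relative to a neighbourhood of a compact subsurface.
\item[(b)] The inclusion $\mathcal{D}_V \to \mathcal{H}_V$ is a weak homotopy
equivalence (cf.~\cite{Sm}, \cite{ES}, \cite{Ha}, \cite{Ep}). The first group is a
Fr\'echet manifold and the second is an ANR \cite{LM}, so it is a homotopy
equivalence.
\item[(c)] A topological embedding into $S$ of a neighbourhood of $V$, if close to the
inclusion, agrees near $V$ with a homeomorphism of $S$ which depends continuously
on it \cite{EK}.
\end{itemize}

We also use that a leafwise smooth family of surfaces is trivial near any
compact subset of a fibre. To see this, embed the family in a Euclidean space by
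leafwise smooth functions and project nearby fibres to the given one. A
trivialization already given near a compact subsurface can be retained by means
of a cut-off function.

\begin{claim}\label{ext}
Let $T$ be a finite-dimensional compact metric space and $\Sigma$ a leafwise
smooth structure on a neighbourhood of a compact set $K \subset S \times T$. Then
some leafwise smooth structure on $S \times T$ agrees with $\Sigma$ near $K$.
\end{claim}

Let $k = \dim T$. Take compact neighbourhoods
$K_0 \supset \cdots \supset K_{k+1}$ of $K$ in the domain of $\Sigma$, each in
the interior of the preceding one. Fix $i \le k$ and $t_0 \in T$. In the fibre
over $t_0$ choose a compact $\Sigma$-smooth subsurface which lies in
$\operatorname{int} K_i$ and contains the fibre of $K_{i+1}$ in its interior.
By (a), local triviality and (c), we obtain a smooth subsurface $V \subset S$, a
neighbourhood $U$ of $t_0$, and a fibre-preserving homeomorphism $\theta$ of
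$S \times U$ with the following properties. The structure $\theta^*\Sigma$ is
the standard one near $V \times U$, and over $U$ we have
\begin{equation}\label{nest}
K_{i+1} \subset \theta(\operatorname{int} V \times U), \qquad
\theta(V \times U) \subset \operatorname{int} K_i .
\end{equation}

Since $\dim T = k$, we can write $T = T_0 \cup \dots \cup T_k$, where each $T_i$
is a finite disjoint union of compact pieces of arbitrarily small diameter. So
we may assume that every piece of $T_i$ lies in such a $U$ for the index $i$.
Suppose that we have a structure over $T_0 \cup \dots \cup T_{i-1}$ which agrees
with $\Sigma$ near $K_i$. Let $T'$ be a piece of $T_i$, and let $Z$ be its
intersection with $T_0 \cup \dots \cup T_{i-1}$. Pulling back by $\theta$, we get a family
$(\Sigma_t)_{t \in Z}$ of smooth structures on $S$ which is standard near
$V \times Z$.

The diffeomorphisms $S \to (S,\Sigma_t)$ fixing $V$ form a principal
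$\mathcal{D}_V$-bundle over $Z$. The associated $\mathcal{H}_V$-bundle is trivial,
so by (b) the bundle itself is trivial. Thus $\Sigma_t$ is the image of the
standard structure under $\phi(t)$, for a continuous map
$\phi : Z \to \mathcal{H}_V$. Multiplying $\phi$ on the right by a map
$Z \to \mathcal{D}_V$ does not change the family. By (b) we can make $\phi$
null-homotopic in this way. As $\mathcal{H}_V$ is an ANR, $\phi$ then extends to
$T'$. This extends the structure over $T'$, and by (\ref{nest}) the extension
agrees with $\Sigma$ near $K_{i+1}$.

Finally, structures over two closed sets of parameters fit together if they agree
over the intersection. Indeed, the transition map between a chart of one and a
chart of the other is a continuous map from part of the intersection to a
Fr\'echet space of smooth maps. It extends by Dugundji's theorem, and after
composing with the extension the two charts agree. Claim \ref{ext} follows by
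induction on $i$.

Now suppose that $Y$ has a leafwise smooth structure near a compact set $K$.
Take a flow box $\R^2 \times T \subset S \times T$, a closed disc
$D \subset \R^2$, and a compact set $K'$ in the interior of $D \times T$ in $Y$.
Apply Claim \ref{ext} to $K \cap (D \times T)$. The new structure near $K'$ and
the old one near $K$ give a structure near $K \cup K'$. Finitely many such sets
$K'$ cover $Y$.
\end{proof}

\begin{setup}\label{cycles}
Let $Y$ be as in Lemma \ref{smooth}, with oriented leaves and a leafwise smooth
structure. A {\it transverse measure} $\nu$ will always be non-negative, locally
finite and holonomy invariant. Integrating over plaques and then against $\nu$
gives a functional $I_\nu$ on leafwise $2$-forms which vanishes on exact forms.
The leafwise de Rham complex is a fine resolution of the sheaf $\mathcal{C}$ of
continuous functions constant on plaques (cf.~\cite[Chapters III, IV]{MS}). So we
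obtain a linear map
$$[\nu] : H^2(Y) \to H^2(Y,\mathcal{C}) \to \R .$$

This map does not depend on the smooth structure. Indeed, by a partition of unity,
$H^2(Y,\mathcal{C})$ is spanned by the images of the groups
$H^2_c(\R^2 \times T,\mathcal{C}) = C_c(T)$ of small open flow boxes. This
identification uses only the orientation, and on $C_c(T)$ the functional is
$\psi \mapsto \int \psi \, d\nu$. Hence $[\nu]$ is natural under orientation
preserving homeomorphisms of laminations. The same holds for a finite covering
of laminations, if $\nu$ is pushed forward by summing over the sheets.

The Euler class of the leafwise tangent bundle is natural under such maps too.
This is because it is the Euler class of the microbundle of pairs of nearby points
on a common plaque.

By an {\it embedding} $\Phi : Y \to \R^p$ we mean a topological embedding which is
leafwise smooth and is an immersion on each leaf. Embeddings exist by a partition
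of unity.
\end{setup}

The next lemma is Sullivan's duality \cite{Su}.

\begin{lemma}\label{HB}
Let $c \in H^2(Y)$ satisfy $[\nu](c) > 0$ for every transverse measure
$\nu \ne 0$. Then there are an embedding $\Phi : Y \to \R^p$ and a smooth closed
$2$-form $\alpha$ near $\Phi(Y)$ such that $\Phi^*[\alpha] = c$ and
$\Phi^*\alpha$ is positive on the leaves.
\end{lemma}

\begin{proof}
Take an embedding $\Phi_0$. By continuity of \v{C}ech cohomology, $c$ is
represented by a closed form $\alpha_0$ near $\Phi_0(Y)$. Suppose that
$\Phi_0^*\alpha_0 + d\eta$ is positive for no leafwise smooth $1$-form $\eta$.
By the Hahn--Banach theorem there is a non-zero positive functional $I$ on
continuous leafwise $2$-forms which kills all $d\eta$ and has
$I(\Phi_0^*\alpha_0) \le 0$. In a flow box, $I$ kills every compactly supported
form $\varphi(y)\psi(t) \, dy_1 \wedge dy_2$ with $\varphi$ smooth and $\int \varphi = 0$. So $I$ is
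locally the product of Lebesgue measure and a measure on the transversal. Thus
$I = I_\nu$ for some $\nu \ne 0$, contrary to the assumption.

Hence some $\Phi_0^*\alpha_0 + d\eta$ is positive. Write $\eta = \sum a_j \, db_j$
with finitely many leafwise smooth functions $a_j$, $b_j$. Add these to $\Phi_0$ as
new coordinates, and set $\alpha := \alpha_0 + \sum da_j \wedge db_j$.
\end{proof}

From here until Lemma \ref{betti}, $f$ is as in Theorem \ref{ThD}. We give
$(\hM,W^u)$ and $(M,W^s)$ leafwise smooth structures by Lemma \ref{smooth}. They
are unrelated to each other and to $f$. By \ref{cycles}, a transverse measure of
either lamination defines a linear form on $H^2(M) = H^2(\hM)$, that is, a class in
$H_2(M)$. The measure $\mu^s$ is transverse to $W^u$. The measure $\mu^u$ is
invariant under holonomy along the fibres of $\pi$, since these lie in stable
sets. So it descends to a transverse measure of $W^s$. Let $u, s \in H^2(M)$ be
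the Poincar\'e duals of $[\mu^u]$ and $[\mu^s]$.

\begin{lemma}\label{eigen}
We have:
\begin{itemize}
\item[(1)] $\lambda > d$.
\item[(2)] $[\nu](\pi^*u) > 0$ for every transverse measure $\nu \ne 0$ of $W^u$,
and $[\nu'](s) > 0$ for every transverse measure $\nu' \ne 0$ of $W^s$. In
particular, $u \cdot s > 0$.
\item[(3)] $f^*u = \lambda u$, $f^*s = (d/\lambda) s$, and $u^2 = s^2 = 0$.
\item[(4)] If $c \in H^2(M)$ and $f^*c = c$, then $c \cdot u = c \cdot s = 0$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Choose $k > C_0$ distinct points in some $W^s_{\varepsilon/2}(x)$ and consider
their $kd^n$ preimages under $f^n$. Two preimages of the same point are at
$\rho_n$-distance $> \varepsilon$, since $f$ is injective on $\varepsilon$-balls.
For large $n$ the same holds for preimages of different points. Otherwise a limit
would give two distinct full orbits which stay $\varepsilon$-close. By (F3),
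$kd^n \le C_0\lambda^n$, so $\lambda > d$.

(2) Locally $\hM$ is the product of an unstable plaque, which carries $\nu'$, and a
local stable set of $\hf$, which carries $\nu$. This defines a measure
$\nu' \times \nu$ on $\hM$. We claim that
\begin{equation}\label{inter}
[\nu] \cdot [\nu'] = (\nu' \times \nu)(\hM).
\end{equation}
The left side is obtained by pulling back the class of the diagonal of
$M \times M$ to $\hM \times M$ and evaluating the cycle $I_\nu \times I_{\nu'}$ of the
product lamination on it. This class comes from the Thom class of the diagonal. So it is
represented by a leafwise $4$-form supported in any given neighbourhood of the
graph of $\pi$. By (F2), a small such neighbourhood is fibred over $\hM$, the fibre
over $\hx$ being a neighbourhood of $(\hx,x)$ in
$W^u_\varepsilon(\hx) \times W^s_\varepsilon(x)$. In the coordinates (F2) this fibre
meets the diagonal once, with local intersection number $+1$. So the form has
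integral $1$ on each fibre, which proves (\ref{inter}). Now (2) follows because
$\mu^u$ and $\mu^s$ have full support.

(3), (4) By (F3) and \ref{cycles}, $f_*[\mu^s] = \lambda[\mu^s]$. Also
$f_*[\mu^u] = (d/\lambda)[\mu^u]$, because a small flow box in $M$ has $d$
preimages, each with $\lambda^{-1}$ times its transverse measure. Thus
$$f^*c \cdot s = \lambda \, (c \cdot s), \qquad
f^*c \cdot u = (d/\lambda)(c \cdot u)$$
for all $c \in H^2(M)$. This and (1) give (4). Since
$f^*c \cdot f^*c' = d \, (c \cdot c')$ and $f^*$ is bijective, we also get the
eigenvalues in (3). Neither of them has square $d$, so $u^2 = s^2 = 0$.
\end{proof}

By Lemmas \ref{HB} and \ref{eigen}(2), we can fix embeddings
$$\Phi : (\hM,W^u) \to \R^p, \qquad \Psi : (M,W^s) \to \R^q$$
and closed forms $\alpha$, $\beta$ near their images which are positive on the
leaves and represent $\pi^*u$ and $s$. Define a continuous map
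$$F = F_n : M \to \R^{p+q}, \qquad
F(x) := \Big( \int_{\pi^{-1}(x)} \Phi \circ \hf^n, \ \Psi(x) \Big).$$
Here the fibre has the probability measure giving equal weight to all inverse
branches. Then $F(x) - (\Phi(\hf^n\hx), \Psi(x))$ tends to $0$ uniformly in $\hx$ as
$n \to \infty$. Consider the four-dimensional subspace
$$E(\hx) := d\Phi(T_{\hf^n\hx}W^u) \oplus d\Psi(T_xW^s) \subset \R^{p+q},$$
and let $P(\hx)$ be the orthogonal projection onto $E(\hx)^\perp$.

\begin{lemma}\label{flat}
Let $\delta > 0$. For every sufficiently small $r > 0$ and every $n \ge n_0(\delta,r)$,
the following hold for all $\hx \in \hM$.
\begin{itemize}
\item[(1)] Let $\hx' \in \hM$ satisfy $\rho_n(x,x') \le 2\varepsilon$ and
$|F(x') - F(x)| \le 10r$. Then
$$\rho_n(x,x') < \varepsilon, \quad \|P(\hx') - P(\hx)\| \le \delta, \quad
|P(\hx)(F(x') - F(x))| \le \delta r.$$
\item[(2)] For every $v \in E(\hx)$ with $|v| \le 10r$, there is an $x' \in M$ with
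$\rho_n(x,x') < \varepsilon$ and $|F(x') - F(x) - v| \le \delta r$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $o(1)$ for a quantity which tends to $0$ as $n \to \infty$, uniformly in the
points involved. The images of the plaques under $\Phi$ and $\Psi$ form compact
families of $C^2$ discs. So in a ball of radius $11r$ about any of its points, such
a disc and its tangent plane are within $O(r^2)$ of each other.

(1) The maps $\Phi$ and $\Psi$ are embeddings of compact spaces. Hence, for small
$r$ and large $n$, the point $x'$ is as close to $x$ as we wish, and so is
$\hf^n\hx'$ to $\hf^n\hx$. This gives the bound on the projections.

By expansivity there is an $m$ such that orbit segments which are
$2\varepsilon$-close at the times $i-m, \dots, i+m$ are at distance
$< \varepsilon$ at time $i$. This applies for $m \le i \le n-m$. For $i < m$ we use
that $x'$ is close to $x$, and for $i > n-m$ that $\hf^n\hx'$ is close to $\hf^n\hx$.
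Thus $\rho_n(x,x') < \varepsilon$.

By compactness, this inequality puts $x'$ within $o(1)$ of $W^s_\varepsilon(x)$, and
$\hf^n\hx'$ within $o(1)$ of $W^u_\varepsilon(\hf^n\hx)$. Therefore
$|P(\hx)(F(x') - F(x))| \le O(r^2) + o(1)$.

(2) Choose $\hy$ on the unstable plaque of $\hf^n\hx$ and $z$ on the stable plaque
of $x$, at leafwise distances $O(r)$ from these points, such that
$$(\Phi(\hy), \Psi(z)) = (\Phi(\hf^n\hx), \Psi(x)) + v + O(r^2).$$
The point $\hy' := \hf^{-n}\hy$ is within $o(1)$ of $\hx$. Set $x' := [\hy',z]$.
Then $x'$ is within $o(1)$ of $z$. For small $r$ we have
$\rho_n(x,y') \le \varepsilon/3$ and $x' \in W^s_{\varepsilon/3}(y')$. Hence
$\rho_n(x,x') < \varepsilon$, and $\hf^n\hx'$ is within $o(1)$ of $\hy$ for any
$\hx'$ over $x'$. So $|F(x') - F(x) - v| \le O(r^2) + o(1)$.
\end{proof}

\begin{setup}
{\bf Proof of Theorem \ref{ThD}}
\end{setup}

We choose first $\delta$ small, then $r$ small, and then $n$ large, as in Lemma
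\ref{flat}. Below, $C$ denotes various constants depending only on $p+q$.

{\it Step 1: separating the sheets of $F$.} For $x \in M$, let $B_x$ be a copy of
the open ball of radius $5r$ about $F(x)$. If $\rho_n(x,x') < \varepsilon$, glue
$B_x$ to $B_{x'}$ by the identity along the whole intersection of the two balls in
$\R^{p+q}$. This is an equivalence relation by Lemma \ref{flat}(1). Let $W$ be the
quotient. Two distinct points of $W$ over the same point of $\R^{p+q}$ lie in disjoint balls,
so $W$ is a Hausdorff manifold. Its natural map $\tau : W \to \R^{p+q}$ is a local
diffeomorphism, and we give $W$ the induced flat metric. The centre $j(x)$ of
$B_x$ depends continuously on $x$. Write $B_x(t)$ for the concentric ball of
radius $t$.

{\it Step 2: the manifold $N$.} Countably many $B_x$ cover $W$. So we can choose a
Borel map $w \mapsto \hx(w)$ with $w \in B_{x(w)}$. Set
$$P_0(w) := P(\hx(w)), \qquad \zeta_0(w) := P_0(w)\big(\tau(w) - F(x(w))\big).$$
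Fix $\hx$, write $P = P(\hx)$, and use the coordinate $v = \tau(w) - F(x)$ on $B_x$.
By Lemma \ref{flat}(1), on $B_x$ we have
$$\|P_0 - P\| \le \delta, \qquad |\zeta_0 - Pv| \le 6\delta r.$$
Convolve $P_0$ and $\zeta_0$ with a fixed radial bump function of mass one,
rescaled to radius $r$. This gives smooth maps $P_1$, $\zeta_1$ on
$W' := \bigcup_x B_x(4r)$. Let $P_2$ be the spectral projection of the symmetric
matrix $P_1$ for its eigenvalues near $1$. Convolution preserves linear functions,
so on $B_x(4r)$ we have
\begin{equation}\label{C2}
\|D^k(P_2 - P)\| \le C\delta r^{-k}, \qquad
|D^k(\zeta_1 - Pv)| \le C\delta r^{1-k} \qquad (k = 0,1,2).
\end{equation}
Define
$$N := \{w \in W' \, ; \, P_2(w)\zeta_1(w) = 0\}.$$

Since $P$ is injective on the image of $P_2$, the equation on $B_x(4r)$ is
equivalent to $PP_2\zeta_1 = 0$. By (\ref{C2}) this reads $Pv = R(v)$, where
$|D^kR| \le C\delta r^{1-k}$ for $k \le 2$. By the contraction principle and the
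implicit function theorem, $N \cap B_x(3r)$ is the part in $B_x(3r)$ of the graph
of a smooth map from the $3r$-ball of $E(\hx)$ to $E(\hx)^\perp$. This map
satisfies the same bounds as $R$. So $N$ is a smooth four-manifold near $j(M)$.

Every point of $N \cap B_x(4r)$ has $|Pv| \le C\delta r$. By Lemma \ref{flat}(2), it
lies in $B_{x'}(C\delta r)$ for some $x'$. Hence $N$ is smooth everywhere. It is
also covered by finitely many closed balls $\overline{B_x(r)}$, so it is compact.
By the bounds on the graph, $j(x)$ has a unique nearest point $g(x)$ on $N$. It is
at distance $\le C\delta r$ and depends continuously on $x$. Replace $N$ by its
component containing $g(M)$.

{\it Step 3: the symplectic forms.} Let $\omega_\pm$ be the pull-back of
$\alpha \pm \beta$ under $\tau : N \to \R^p \times \R^q$. These forms are closed.
The products of a tangent plane to $\Phi(W^u)$ and a tangent plane to $\Psi(W^s)$,
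together with their base points, form a compact family which is independent of
$\delta$, $r$ and $n$. On each of them
$$(\alpha \pm \beta)^2 = \pm 2 \, \alpha \wedge \beta \ne 0 .$$
By Step 2, all tangent planes of $N$ are close to this family when $\delta$ and $r$
are small. So $\omega_+$ and $\omega_-$ are symplectic, with opposite orientations.

The second component of $\tau_{|N}$ takes values close to $\Psi(M)$. Composing it
with a fixed neighbourhood retraction onto $\Psi(M) \cong M$, we get
$g' : N \to M$ with $g'g \simeq \id$. Hence $g^*$ is surjective on integral
cohomology, and $g$ has degree $\pm 1$. By Poincar\'e duality $g^*$ is also injective.

{\it Step 4: the Chern numbers.} The map $\tau g \pi$ is uniformly close to
$(\Phi\hf^n, \Psi\pi)$. Since $\pi^*$ is injective, we get
$$g^*[\omega_\pm] = (f^n)^*u \pm s = \lambda^n u \pm s .$$
Orthogonal projection identifies $(g\pi)^*TN$ with the bundle
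$$E = (\hf^n)^*TW^u \oplus \pi^*TW^s .$$
Under this identification $\omega_\pm$ is close to $\alpha \oplus (\pm\beta)$, so the two
are homotopic through non-degenerate forms. Therefore
$$\pi^*g^*c_1(N,\omega_\pm) = (\hf^n)^*e^u \pm \pi^*e^s,$$
where $e^u$ and $e^s$ are the Euler classes of $TW^u$ and $TW^s$. By \ref{cycles},
$\hf^*e^u = e^u$ and $f^*e^s = e^s$. So $g^*c_1(N,\omega_\pm)$ is fixed by $f^*$.
By Lemma \ref{eigen}(4) it is orthogonal to $\lambda^n u \pm s$. This proves
Theorem \ref{ThD}.

\begin{lemma}\label{betti}
Under the assumption of Theorem $\ref{ThD}$, we have $\chi(M) = 0$ and
$b_1(M) \in \{3,4\}$.
\end{lemma}

\begin{proof}
We use two theorems on a closed symplectic four-manifold $(N,\omega)$.
\begin{itemize}
\item[(a)] If $b^+ > 1$ and $c_1 \cdot [\omega] = 0$, then $c_1$ is torsion
(Taubes \cite{Ta1}, \cite{Ta2}).
\item[(b)] If $c_1$ is torsion, then $b^+ \le 3$ (Bauer \cite{Ba}, Li \cite{Li}).
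\end{itemize}

By Lemma \ref{eigen}, $u$ and $s$ span a hyperbolic plane, so $b^+, b^- \ge 1$.
Suppose that $b^+ = b^- = 1$. The isotropic lines of an indefinite unimodular form
of rank two are rational. So the eigenvalue $d/\lambda$ of $s$ is an integer. This
contradicts $0 < d/\lambda < 1$.

Exchanging $\omega_+$ and $\omega_-$ if necessary, we may thus assume that
$b^+ > 1$ for the orientation of $\omega_+$. By Theorem \ref{ThD}, (a) and (b),
we have $b^+ \in \{2,3\}$ and
$$0 = c_1(N,\omega_+)^2 = 4 - 4b_1 + 5b^+ - b^- .$$
Reducing modulo $4$ shows that $b^- \ne 1$. So (a) applies to $\omega_-$ too, and
$4 - 4b_1 + 5b^- - b^+ = 0$. Hence $b^+ = b^- = b_1 - 1$, and the lemma follows.
\end{proof}

\begin{lemma}\label{cover}
Under the assumption of Theorem $\ref{ThA}$, there is a finite regular cover
$M' \to M$ with the following properties.
\begin{itemize}
\item[(1)] $f$ lifts to a transitive TA-covering $f'$ of $M'$, and $(f')^2$ is oriented.
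\item[(2)] $\chi(M') = 0$ and $b_1(M') \in \{3,4\}$. Every finite cover of $M'$ has
the same first Betti number as $M'$.
\end{itemize}
\end{lemma}

\begin{proof}
For $k \ge 2$, the intersection of all subgroups of index $\le k$ in $\pi_1(M)$ has
finite index and is mapped into itself by every endomorphism. So $f$ lifts to a
TA-covering $f_k$ of the corresponding regular cover $M_k$. Both $M_k$ and its
stable foliation are orientable, so $f_k^2$ is oriented.

We check that $f_k$ is transitive. There is an endomorphism $\varphi$ of the deck
group $G$ with $f_k\gamma = \varphi(\gamma)f_k$. Choose $i$ with
$\varphi^i(G) = \varphi^{i+1}(G)$. For $y \in M$, let $Q_y$ be the image under
$f_k^i$ of the fibre over $y$. Then $f_k(Q_y) \subset Q_{f(y)}$, and these two sets
and $Q_y$ all have $\#\varphi^i(G)$ points. So $f_k : Q_y \to Q_{f(y)}$ is bijective.
If $y$ is periodic, $Q_y$ therefore consists of periodic points. These points are
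dense, since $f_k^i$ is onto. By (F1), $f_k$ and $f_k^2$ are transitive.

By Lemma \ref{betti}, $\chi(M_k) = 0$ and $b_1(M_k) \in \{3,4\}$. Every finite cover
of $M$ is covered by some $M_k$, and $b_1$ does not decrease in finite covers. So
we can take $M' = M_k$ with $b_1(M_k)$ maximal.
\end{proof}

\begin{setup}\label{ab}
In the next three lemmas we write $(M,f)$ for the pair $(M',f')$ of Lemma
\ref{cover}. Let $H := H_1(M,\Z)/\text{torsion} \cong \Z^{\ell}$, so
$\ell \in \{3,4\}$. Let $A$ be the endomorphism of $H$ induced by $f$; it is
injective. Let $X \to M$ be the cover with group $H$, and fix a lift $\tilde f$ of
$f$ to $X$. Then $\tilde f(\tilde x + v) = \tilde f(\tilde x) + Av$ for $v \in H$.
A point $x \in \Fix(f^k)$ has a class
$$\kappa(x) \in H/(A^k - 1)H, \qquad \text{defined by} \quad
\tilde f^k(\tilde x) = \tilde x + \kappa(x).$$
Fix an even $m > 0$ such that $f^m$ has a fixed point.
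\end{setup}

\begin{lemma}\label{count}
Let $k$ be a positive multiple of $m$.
\begin{itemize}
\item[(1)] $H_*(M,\C_\xi) = 0$ for every character $\xi \ne 1$ of $H$ of finite order.
\item[(2)] The Lefschetz number $L(f^k)$ equals $\#\Fix(f^k) > 0$.
\item[(3)] No eigenvalue of $A$ is a root of unity, and all fibres of
$\kappa : \Fix(f^k) \to H/(A^k-1)H$ have the same number of points.
\end{itemize}
\end{lemma}

\begin{proof}
(1) The cyclic cover defined by $\xi$ has the same $b_1$ as $M$. So
$H_1(M,\C_{\xi^{\pm 1}}) = 0$. Also $H_0(M,\C_{\xi^{\pm 1}}) = 0$. By duality
$H_3$ and $H_4$ vanish. Then $H_2$ vanishes because $\chi(M) = 0$.

(2) At a fixed point of $f^k$, take the coordinates (F2) for its periodic past.
Then $f^k$ is a product $\phi^u \times \phi^s$ of orientation preserving local
homeomorphisms of the plane. The origin is attracting for $\phi^s$ and for
$(\phi^u)^{-1}$, so it has index $1$ for both. Since
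$\id - \phi^u = -(\id - (\phi^u)^{-1}) \circ \phi^u$, it has index $1$ for $\phi^u$
too. So every fixed point of $f^k$ has index $1$.

(3) Let $\xi$ be a character of $H/(A^k-1)H$. By the twisted Lefschetz formula
(cf.~\cite{Ji}) and the computation of the indices, the sum
$$\sum_{x \in \Fix(f^k)} \xi(\kappa(x))$$
is the alternating sum of the traces of $\tilde f^k$ on $H_*(M,\C_\xi)$. By (1), it
vanishes if $\xi \ne 1$ has finite order. If $H/(A^k-1)H$ were infinite, such
characters would accumulate at $1$, and we would get $\#\Fix(f^k) = 0$. So this
group is finite for every multiple $k$ of $m$, which is the first assertion. The
second follows by Fourier inversion.
\end{proof}

\begin{lemma}\label{torus}
We have $\ell = 4$, the matrix $A$ is hyperbolic, and
$\kappa : \Fix(f^k) \to H/(A^k-1)H$ is bijective for every positive multiple $k$ of $m$.
\end{lemma}

\begin{proof}
We may replace $f$ by $f^m$ and assume that $f$ is oriented and has a fixed point. Set
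$$V := \{\xi \in \Hom(H,\C^*) \, ; \, H_*(M,\C_\xi) \ne 0\}.$$
This set is Zariski closed. By transfer, it is mapped into itself by the isogeny
$A^* : \xi \mapsto \xi \circ A$.

We claim that $V = \{1\}$. Some component $V_0$ of maximal dimension is mapped onto
itself by a power of $A^*$. This power preserves the identity component $S_0$ of the
stabilizer of $V_0$ under translations. A subvariety of an algebraic torus with
finite stabilizer, such as $V_0/S_0$, is of logarithmic general type \cite{I1}. A
dominant endomorphism of such a variety has finite order
(cf.~\cite[Chapter 11]{I2}). So a power of $A^*$ fixes $V_0/S_0$ pointwise. By Lemma
\ref{count}(3), its fixed points in the quotient torus form a finite group. Hence
$V_0$ is a translate of $S_0$ by a point of finite order. By Lemma \ref{count}(1),
$S_0$ is trivial, so $V$ is finite. Every point of $V$ is now preperiodic under $A^*$,
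and hence of finite order. This proves the claim.

We next use Milnor's duality argument (cf.~\cite{Mi}). Let $R := \Q[H]$. The chain
complex of $X$ is homotopy equivalent to a finite complex of finitely generated
free $R$-modules, and $V$ is the support of its homology. So each $H_i(X,\Q)$ is
finite-dimensional, and $H$ acts on it unipotently. For such a module,
$\Ext^j_R(\,\cdot\,,R)$ vanishes for $j \ne \ell$ and preserves the dimension for
$j = \ell$. The universal coefficient spectral sequence and Poincar\'e duality give
\begin{equation}\label{dual}
\dim H_i(X,\Q) = \dim H^{\ell+i}(M,R) = \dim H_{4-\ell-i}(X,\Q).
\end{equation}
Consider also the $f$-equivariant spectral sequence
$$E_2^{ij} = H^i(H, H^j(X,\Q)) \Rightarrow H^{i+j}(M,\Q).$$

Suppose that $\ell = 3$. By (\ref{dual}), $X$ has the rational cohomology of a
circle, with trivial action of $H$. Let $e$ be the eigenvalue of $\tilde f$ on
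$H^1(X,\Q)$. Since $b_1(M) = 3$, the differential
$H^1(X,\Q) \to \bigwedge^2 H^1(M,\Q)$ is injective. Its image corresponds to an
invariant rational plane in $H^1(M,\Q)$. So $A$ has eigenvalues $a$, $b$, $c$ with
$|a| \ge |b|$, where $ab = e$ and $c$ are non-zero integers. Moreover,
$$L(f^k) = (1-a^k)(1-b^k)(1-c^k)(1-e^k).$$
This is never zero, so $|c|, |e| \ge 2$, $|a| > 1$ and $b \ne 1$. By (F3) and Lemma
\ref{count}(2),
$$\lambda \ge \limsup_{k \to \infty} L(f^k)^{1/k} \ge |ace| .$$
But $\lambda$ is an eigenvalue on $H^2(M)$ by Lemma \ref{eigen}. So it is a product
of two of $a$, $b$, $c$, $e$, and every such product has modulus $< |ace|$. This is
a contradiction.

Thus $\ell = 4$, and $X$ is rationally acyclic by (\ref{dual}). Hence
$H^*(M) = \bigwedge^* H^1(M)$ and
$$\#\Fix(f^k) = \det(1-A^k) = \#\big(H/(A^k-1)H\big).$$
By Lemma \ref{count}(3), $\kappa$ is bijective.

Finally, suppose that $A$ has an eigenvalue $z$ with $|z| = 1$. It is not a root of
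unity, so its minimal polynomial is reciprocal of degree four. By Kronecker's
theorem the eigenvalues of $A$ are then $z^{\pm 1}$ and $a^{\pm 1}$ with $a$ real.
So the only real eigenvalue on $H^2(M) = \bigwedge^2 H^1(M)$ is $1$. This
contradicts $\lambda > 1$.
\end{proof}

Let $(\hT,\hat A)$ be the natural extension of $A$ on $\T^4 = (H \otimes \R)/H$.
It is an expansive automorphism of a compact connected abelian group, with dense
periodic points.

\begin{lemma}\label{conj}
$(\hM,\hf)$ is topologically conjugate to $(\hT,\hat A)$.
\end{lemma}

\begin{proof}
We first construct the semiconjugacy of Franks \cite{Fr}. Take a continuous
$H$-equivariant map $\tilde\psi : X \to \R^4$, inducing $\psi : M \to \T^4$. The
difference $\tilde\psi \tilde f - A\tilde\psi$ descends to a map $\eta : M \to \R^4$.
Since $A$ is hyperbolic and $\hf$ is invertible, the equation
$$w \circ \hf - Aw = \eta \circ \pi$$
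has a continuous solution $w : \hM \to \R^4$. It is given by geometric series on
the expanding and the contracting subspaces of $A$. Then $h := \psi\pi - w$
satisfies $h\hf = Ah$. So $\hat h := (h\hf^i)_{i \in \Z}$ is a semiconjugacy
$\hM \to \hT$.

Let $m$ divide $k$. For $\hx \in \Fix(\hf^k)$, the definitions give
$$h(\hx) = (A^k-1)^{-1}\kappa(x) \pmod H .$$
By Lemma \ref{torus}, $\hat h$ maps $\Fix(\hf^k)$ bijectively onto $\Fix(\hat A^k)$.
Hence $\hat h$ is surjective, and it is injective on the set of periodic points.

Consider $\hf \times \hf$ on the compact set
$$Z := \{(\hx,\hy) \in \hM \times \hM \, ; \, \hat h(\hx) = \hat h(\hy)\},$$
which contains the diagonal $\Delta$. A sufficiently fine periodic pseudo-orbit in
$Z$ is closely shadowed by the orbit of a pair of periodic points. The images of
these two orbits in $\hT$ stay close, so they coincide by expansivity. Thus the
pair lies in $\Delta$. It follows that every chain recurrent point of $Z$ lies in
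$\Delta$. In particular, the $\alpha$- and $\omega$-limit sets of any $z \in Z$
lie in $\Delta$. Since $\Delta$ is transitive, $z$ itself is then chain recurrent.
So $Z = \Delta$, and $\hat h$ is a homeomorphism.
\end{proof}

\begin{setup}
{\bf Proof of Theorem \ref{ThA}(1)}
\end{setup}

We return to the notation $(M',f')$ of Lemma \ref{cover}. By Lemma \ref{conj}, the
inverse limits of $(M',f')$ and $(\T^4,A)$ are homeomorphic. Homotopy classes of
maps from an inverse limit of compact spaces to a compact manifold form the direct
limit of those from the finite stages. Applying this to $\hat h$ and its inverse,
we find maps $M' \to \T^4 \to M'$ whose composite is homotopic to an iterate of
$f'$. A covering is injective on all homotopy groups. So $M'$ is aspherical and
$\pi_1(M')$ embeds in $\Z^4$. Hence $\pi_1(M') \cong \Z^4$.

Thus $M$ is aspherical, and $\pi_1(M)$ is torsion free and virtually $\Z^4$. So $M$
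is homotopy equivalent to a flat manifold. A homotopy equivalence of closed
aspherical four-manifolds with virtually polycyclic fundamental group is homotopic
to a homeomorphism \cite[\S 11.5]{FQ}. This applies to $M$ and to $M'$. Together
with Lemma \ref{conj}, it proves (1).

\begin{setup}
{\bf Proof of Theorem \ref{ThA}(2)}
\end{setup}

The lift $f'$ is special too. Identify its natural extension with $(\hT,\hat A)$,
and let $\mathcal{R} \subset \hT \times \hT$ be the closed equivalence relation whose
classes are the fibres of $\pi : \hT \to M'$. The unstable leaves of $\hT$ are the
orbits of the expanding subspace $E^u$ of $A$, acting by translations.

Let $(\hx,\hy) \in \mathcal{R}$, and let $t \in E^u$ be small. Since $f'$ is special,
$(\hx + t, \hy + t') \in \mathcal{R}$ for some small $t' \in E^u$. The fibres of $\pi$
shrink uniformly under $\hat A^n$, so $\hat A^n(t - t')$ is close to $0$ for all $n$
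beyond a fixed bound. It is close to $0$ for the remaining $n \ge 0$ because $t$ and
$t'$ are small. Hence $t = t'$. So the set of $t \in E^u$ with
$(\hx + t, \hy + t) \in \mathcal{R}$ is open and closed, and equals $E^u$.

By (F1), $E^u$ is dense in $\hT$. So $\mathcal{R}$ is invariant under all
translations, and its classes are the cosets of a closed subgroup $\Gamma$. Thus
$M' = \hT/\Gamma$ is a compact connected abelian group and a manifold, hence a
torus. The map $f'$ is an endomorphism of this torus, and it acts on the first
homology by $A$. So we may assume that $(M',f') = (\T^4,A)$.

It remains to show that the deck group $G$ of $M' \to M$ acts by affine maps. Write
a lift of $\gamma \in G$ to $\R^4$ as a linear map plus a periodic map $b_\gamma$.
Consider the compact set
$$D_\gamma := \{b_\gamma(x) - b_\gamma(y) \, ; \, x, y \in \R^4\}.$$
We have $A\gamma = \varphi(\gamma)A$ for an endomorphism $\varphi$ of $G$. This gives
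$AD_\gamma = D_{\varphi(\gamma)}$. Since $G$ is finite, some $A^iD_\gamma$ is mapped
onto itself by a positive power of $A$. As $A$ is hyperbolic, this compact set is
$\{0\}$. Hence $b_\gamma$ is constant. So $M = \T^4/G$ is flat, and $f$ is a
hyperbolic affine endomorphism. This proves Theorem \ref{ThA}.

\begin{setup}
{\bf Proof of Corollaries \ref{CorB} and \ref{CorC}}
\end{setup}

Let $f$ be a transitive Anosov homeomorphism of a closed four-manifold. By
\ref{basic}, the dimensions of the local stable and unstable sets are constant and
add up to four. Neither is zero, since an infinite compact metric space has no
positively expansive homeomorphism (cf.~\cite[Chapter 2]{AH}). If one of them is
one, the corresponding factor is a one-manifold and Theorem \ref{NeThm} applies.
Otherwise Theorem \ref{ThA}(2) applies. This proves Corollary \ref{CorB}.

An Anosov endomorphism is a TA-covering. The restriction of a diffeomorphism to a
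locally maximal hyperbolic set is expansive and has the shadowing property
(cf.~\cite{AH}). So Corollary \ref{CorC} follows from Theorem \ref{ThA}(1) and
Corollary \ref{CorB}.

\end{document}
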